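\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\BB{{\mathbb B}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\H{{\cal H}}
\def\p{\partial}
\def\ov{\overline}
\def\wt{\widetilde}
\def\<{\langle}
\def\>{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{\bf On the Linearity Problem for Holomorphic Maps between Balls without Boundary Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\BB^n$ be the unit ball of $\CC^n$ and let $d$ be its invariant distance, normalized by $d(0,z)=\tanh^{-1}|z|$. A holomorphic map $F:\BB^n\to\BB^N$ is called linear if it becomes $z\mapsto(z,0)$ after composition with automorphisms of the two balls. By the Schwarz lemma, $F$ never increases distances. To measure how much it can decrease them, put
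$$
m_F(R)=\inf\{d(F(z),F(w)):\ d(z,w)=R\},\qquad R>0.
$$
Our main result is the following rigidity theorem.

\begin{theorem}\label{main}
Let $F$ be a holomorphic map from $\BB^n$ into $\BB^N$ with $2\le n\le N\le 2n-1$. If $m_F(R)>0$ for one value of $R$, then $F$ is linear.
\end{theorem}

In this range, therefore, either $m_F(R)=R$ for all $R$ or $m_F(R)=0$ for all $R$. No properness, boundary regularity or symmetry is assumed. In particular, every holomorphic quasi-isometric embedding is linear. The bound on $N$ cannot be improved.

\begin{example}\label{ex}
For $0<s<1$, consider D'Angelo's nonlinear map \cite{DA}
$$F(z)=(z_1,\dots,z_{n-1},\sqrt{1-s}\,z_n,\sqrt s\,z_nz)$$
from $\BB^n$ into $\BB^{2n}$. We have $1-\<F(z),F(w)\>=(1-\<z,w\>)(1+sz_n\ov{w_n})$. By (\ref{Phi}) below, $\cosh d(F(z),F(w))\ge\frac{1-s}{1+s}\cosh d(z,w)$. Hence $m_F(R)>0$ for all large $R$.
\end{example}

A conjecture of Siu and Mok, recorded by Huang, Ji and Yin as \cite[Conjecture 1.4]{HJY}, says that a proper holomorphic map between balls, with source of dimension at least two, is linear if its image has a compact quotient. Theorem \ref{main} proves it whenever the codimension is smaller than the dimension.

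\begin{theorem}\label{siu}
Let $F$ be a proper holomorphic map from $\BB^n$ into $\BB^N$ with $2\le n\le N\le 2n-1$, and let $M=F(\BB^n)$. Suppose that a subgroup $\Gamma$ of ${\rm Aut}(\BB^N)$ preserves $M$ and that $M/\Gamma$ is compact. Then $F$ is linear.
\end{theorem}

\begin{corollary}\label{rep}
Let $\Gamma$ be a cocompact lattice in ${\rm Aut}(\BB^n)$, and let $2\le n\le N\le 2n-1$. For every injective homomorphism $\rho:\Gamma\to{\rm Aut}(\BB^N)$ with discrete image, there is a $\rho$-equivariant map $\BB^n\to\BB^N$ which is linear or the conjugate of a linear map.
\end{corollary}

The hypothesis of Theorem \ref{main} is uniform in the pair $(z,w)$. One may ask whether a lower bound from a single base point would do. Such a bound is what H\"older continuity provides: a proper map of class $C^\alpha$ on the closed ball satisfies $d(F(0),F(z))\ge\alpha\,d(0,z)-C$. Our second result shows that this is not enough, even in codimension one.

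\begin{theorem}\label{holder}
For each $n\ge2$ there is an $\alpha=\alpha(n)>0$ with the following property. For every $N>n$, every holomorphic map from $\BB^n$ into $\BB^N$ is a locally uniform limit of proper holomorphic maps from $\BB^n$ into $\BB^N$ of class $C^\alpha(\ov{\BB^n})$. In particular, for every $N>n$ there is such a proper map whose image lies in no affine hyperplane.
\end{theorem}

So the linearity theorem and all the gap theorems fail for H\"older maps of small exponent.

We now place these statements among earlier results. Alexander \cite{Al} showed that proper holomorphic self-maps of $\BB^n$, $n\ge2$, are automorphisms. In positive codimension, linearity of proper maps was obtained by Webster \cite{We} for $N=n+1\ge4$ and $C^3$ boundary values. Faran \cite{Fa} proved it for $N\le 2n-2$ and real analytic boundary values, and Huang \cite{Hu} in the same range for $C^2$ boundary values. For $N=2n-1\ge5$, Huang and Ji \cite{HJ} proved that the only other $C^2$ map, up to automorphisms, is the Whitney map $(z_1,\dots,z_{n-1},z_nz)$, which is not an immersion. For larger $N$, linearity gives way to the gap phenomenon; see \cite{HJY,GN} and the recent preprint \cite{WYZ}. All of this work starts from the equation satisfied by $F$ on the sphere.

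A second line of work replaces boundary regularity by a group. The closest predecessor of Theorem \ref{main} is the theorem of Cao and Mok \cite{CM}. It says that a holomorphic {\it immersion} of a compact quotient of $\BB^n$ into a quotient of $\BB^N$, $N\le2n-1$, is totally geodesic. It is often quoted for the case $N\le 2n-1$ of the Siu--Mok conjecture, but the conjecture does not assume that $F$ is an immersion. Neither properness nor equivariance alone implies this, as the Whitney map and the ramified maps of Mostow and Toledo \cite{To} show. Theorem \ref{siu} removes the immersion hypothesis, and Theorem \ref{main} removes the group as well. Corollary \ref{rep} should be compared with the local rigidity theorem of Goldman and Millson \cite{GM} and with Corlette's theorem on representations of maximal volume \cite{Co}. For results in arbitrary codimension under additional hypotheses, see \cite{GWZ,HP,Du}.

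On the flexible side, L\o w \cite{Lo} and Forstneri\v c \cite{Fo} constructed non-smooth proper maps in large codimension. Dor \cite{Do} and Hakim \cite{Ha} constructed continuous ones in codimension one. Stens\o nes \cite{St} obtained H\"older examples of any exponent less than $1/6$ when $N$ is large. Theorem \ref{holder} gives H\"older examples in the range where smooth maps are rigid.

Two questions are not settled here. We do not prove the Siu--Mok conjecture for $N\ge2n$, and we do not find the best exponent in Theorem \ref{holder}.

Here is the plan of the proof of Theorem \ref{main}. We pass to the compact family of all limits of $F$ under automorphisms, in which extremal problems have solutions. In \S3 we study a pair of points whose distance is compressed the most. Since $2n>N$, the pair can be moved so that its two images move in parallel, and the second variation shows that the differential of $F$ is bounded below. In \S4 we study a tangent vector that is compressed the most. Here the second variation is degenerate, and it only forces the map to be linear on a subball. In \S5 we use $2n>N$ once more to construct an analytic set over this subball. It carries a holomorphic function which tends to zero at the boundary but is not identically zero, and this is the desired contradiction.

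The dimension count is the one behind the theorems of Feder \cite{Fe} and Fulton--Hansen \cite{FH} in projective space. The use of a second variation at an extremal pair goes back to Frankel \cite{Fr}. Theorem \ref{holder} is proved in \S6, which is independent of \S\S2--5.

\section{Notations and Preliminaries}

We write $\<z,w\>=\sum z_j\ov{w_j}$, and $e_1,e_2,\dots$ for the standard basis of both $\CC^n$ and $\CC^N$. In either ball, the length of a tangent vector $v$ at $z$ is given by
\begin{equation}\label{metric}
\|v\|_z^2=\frac1{1-|z|^2}\Big(|v|^2+\frac{|\<v,z\>|^2}{1-|z|^2}\Big).
\end{equation}
We also set
\begin{equation}\label{Phi}
\Phi(z,w)=\log\cosh^2d(z,w)=\log\frac{|1-\<z,w\>|^2}{(1-|z|^2)(1-|w|^2)}.
\end{equation}
Both quantities are invariant under automorphisms and are not increased by holomorphic maps. See \cite{Ru} for these facts.

Given $F$, let $\H$ be the closure of the set
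$$\{\tau\circ F\circ\sigma:\ \sigma\in{\rm Aut}(\BB^n),\ \tau\in{\rm Aut}(\BB^N)\}$$
in the space of holomorphic maps $\BB^n\to\BB^N$, with the topology of locally uniform convergence. The family $\H$ is invariant under both automorphism groups, and $m_g\ge m_F$ for all $g\in\H$. By Montel's theorem, $\H_0=\{g\in\H:g(0)=0\}$ is compact.

For $0\le k\le n$, write $z=(z',z'')$ with $z'\in\CC^k$, and split $\CC^N$ in the same way. We identify $\BB^k$ with $\{z''=0\}$ in both balls, $\BB^0$ being a point.

\begin{lemma}\label{schwarz}
Let $g:\BB^n\to\BB^N$ be holomorphic, with $g(0)=0$ and $dg_0(e_j)=e_j$ for $j\le k$. Then $g(z',0)=(z',0)$ and
\begin{equation}\label{normal}
g(z',z'')=(z',h(z')z'')+O(|z''|^2),
\end{equation}
where $h$ is a holomorphic matrix function on $\BB^k$ with operator norm $\|h\|\le1$. If $\|h(0)\|<1$, then $\|h\|<1$ everywhere.
\end{lemma}

\begin{proof}
Let $u\in\CC^k\times0$ be a unit vector. The Schwarz lemma gives $\<g(tu),u\>=t$ and $|g(tu)|\le|t|$, so $g(tu)=tu$. At a point $(z',0)$, the splitting into $z'$ and $z''$ directions is orthogonal for (\ref{metric}) in both balls. On the second factor, the metric is $(1-|z'|^2)^{-1}$ times the Euclidean one. A linear contraction which is isometric on a subspace maps its orthogonal complement into the orthogonal complement of its image. This gives (\ref{normal}) and $\|h\|\le1$. The last assertion is the maximum principle.
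\end{proof}

For $a\in\BB^k$, let $\varphi_a$ be the standard involution of $\BB^k$ exchanging $a$ and $0$. It extends to an involution of either ball by
\begin{equation}\label{inv}
\phi_a(z',z'')=(\varphi_a(z'),\,j_a(z')z''),\qquad j_a(z')=-\frac{\sqrt{1-|a|^2}}{1-\<z',a\>}.
\end{equation}
At every point, $d\phi_a$ multiplies vectors of the form $(0,q)$ by a nonzero scalar. If $g$ has the form (\ref{normal}), then so does $\phi_a\circ g\circ\phi_a$, with $h\circ\varphi_a$ in place of $h$.

\section{Analysis on the two-point function}

We first compute the derivatives of $\Phi$ at a pair $(0,te_1)$ with $0\le t<1$. Put
$$c=\sqrt{1-t^2}=e^{-\Phi(0,te_1)/2}.$$
We let $(\xi,\eta)\in\CC^n\times\CC^n$ stand for the pair of tangent vectors $\xi$ at $0$ and $(c^2\eta_1,c\eta_2,\dots,c\eta_n)$ at $te_1$. Their invariant lengths are $|\xi|$ and $|\eta|$. Write $L$ for the Levi form.

\begin{lemma}\label{levi}
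At $(0,te_1)$ we have $\p\Phi(\xi,\eta)=t(\eta_1-\xi_1)$. If $\xi_1=\eta_1$, then
$$
L\Phi(\xi,\eta)\ge(1-c)\big(|\xi|^2+|\eta|^2+2c|\xi_1|^2\big),
$$
with equality when $\xi=\eta$.
\end{lemma}

\begin{proof}
Differentiating (\ref{Phi}) gives the first formula, and also
$$
L\Phi(\xi,\eta)=|\xi|^2+|\eta|^2-2c^2\,{\rm Re}(\xi_1\ov{\eta_1})-2c\,{\rm Re}\sum_{j\ge2}\xi_j\ov{\eta_j}.
$$
Now use $2\,{\rm Re}(\xi_j\ov{\eta_j})\le|\xi_j|^2+|\eta_j|^2$ for $j\ge2$.
\end{proof}

The next proposition carries separation from the scale $R$ down to the infinitesimal scale.

\begin{proposition}\label{imm}
Assume that $N\le2n-1$ and $m_F(R)>0$. Then
\begin{equation}\label{lambda}
\lambda:=\inf_{z\in\BB^n,\ v\ne0}\frac{\|dF_z(v)\|_{F(z)}}{\|v\|_z}>0.
\end{equation}
\end{proposition}

\begin{proof}
Let $x_1=\log\cosh^2R$ and $\chi(x)=\kappa\,x\exp(e^x)$, where $\kappa>0$ is chosen so that $\chi(x_1)=\log\cosh^2m_F(R)$. Since $1+xe^x\ge e^x$, we have
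\begin{equation}\label{chi}
\chi'(x)\ge\frac{e^x}{x}\,\chi(x),\qquad x>0.
\end{equation}
We claim that
$$
\Psi_g(z,w):=\Phi(g(z),g(w))-\chi(\Phi(z,w))\ge0
$$
whenever $g\in\H$ and $\Phi(z,w)\le x_1$. Letting $w\to z$ then gives $\lambda^2\ge\kappa e$.

Suppose that the claim is false. By invariance and the compactness of $\H_0$, the function $\Psi$ attains a negative minimum at some $(g,z,w)$. Put $x=\Phi(z,w)$ and $y=\Phi(g(z),g(w))$, so that $y<\chi(x)$. Since $\Psi\ge0$ when $x=0$ or $x=x_1$, we have $0<x<x_1$. Thus $(z,w)$ is a local minimum of $\Psi_g$ in $\BB^n\times\BB^n$.

After applying automorphisms, we may assume that
$$z=0,\quad w=te_1,\quad g(0)=0,\quad g(w)=\wt te_1,\qquad t>0,\ \wt t\ge0.$$
Put $c=e^{-x/2}$ and $\wt c=e^{-y/2}$. Let $(\wt\xi,\wt\eta)\in\CC^N\times\CC^N$ represent the image of $(\xi,\eta)$ under the differential of $g\times g$. Then $|\wt\xi|\le|\xi|$ and $|\wt\eta|\le|\eta|$. By Lemma \ref{levi}, the equation $\p\Psi_g=0$ reads
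$$
\wt t\,(\wt\eta_1-\wt\xi_1)=\chi'(x)\,t\,(\eta_1-\xi_1)\qquad\hbox{for all }\xi,\eta.
$$
It follows that $\wt t>0$ and that
\begin{equation}\label{first}
\wt\xi_1=b\,\xi_1,\qquad\wt\eta_1=b\,\eta_1,\qquad\hbox{where } 0<b=\chi'(x)t/\wt t\le1.
\end{equation}

The condition $\wt\xi=\wt\eta$ consists of $N$ linear equations in $2n$ unknowns, so it has a solution $(\xi,\eta)\ne0$. By (\ref{first}) this solution satisfies $\xi_1=\eta_1$, and hence $\p\Phi(\xi,\eta)=0$. The term containing $\chi''$ therefore drops out of the inequality $L\Psi_g(\xi,\eta)\ge0$. Applying Lemma \ref{levi} in both balls, we get
$$
\chi'(x)(1-c)\big(|\xi|^2+|\eta|^2+2c|\xi_1|^2\big)\le(1-\wt c)\big(|\wt\xi|^2+|\wt\eta|^2+2\wt c\,|\wt\xi_1|^2\big).
$$
Put $A=|\xi|^2+|\eta|^2+2|\xi_1|^2>0$. The left side is at least $\chi'(x)c(1-c)A$. By (\ref{first}), the right side is at most $(1-\wt c)A$. Since $c(1-c)\ge xe^{-x}/2$ and $1-\wt c\le y/2$, we obtain
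$$
\chi'(x)\le\frac{e^x}{x}\,y<\frac{e^x}{x}\,\chi(x).
$$
This contradicts (\ref{chi}).
\end{proof}

\section{Partial linearity and the extremal directions}

Throughout this section we assume that the number $\lambda$ in (\ref{lambda}) satisfies $0<\lambda<1$. Every $g\in\H$ satisfies
\begin{equation}\label{lower}
\|dg_z(v)\|_{g(z)}\ge\lambda\|v\|_z.
\end{equation}
By compactness, equality holds for some $g\in\H_0$ and some $v\neq0$ at the origin. We fix such a $g$. After unitary changes of coordinates, $dg_0(e_j)=\lambda_je_j$, where
$$
1=\lambda_1=\dots=\lambda_k>\lambda_{k+1}\ge\dots\ge\lambda_n=\lambda,\qquad0\le k\le n-1.
$$
By Lemma \ref{schwarz}, $g$ has the form (\ref{normal}) with $\|h\|<1$ on $\BB^k$.

Call $a\in\BB^k$ {\it extremal} if $h(a)e_n=\lambda e_n$. The origin is extremal. By (\ref{lower}), $|h(a)u|\ge\lambda|u|$ for all $u$. At an extremal point, $e_n$ is therefore an eigenvector of $h(a)^*h(a)$ with eigenvalue $\lambda^2$, and so
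\begin{equation}\label{adj}
h(a)^*e_n=\lambda e_n.
\end{equation}
Let $V\subset\CC^N$ be the span of the $e_j$ with $j>k$ and $j\ne n$. By an {\it arc} we mean a holomorphic map defined near $0\in\CC$.

\begin{lemma}\label{arc}
Let $a$ be extremal. Let $t\mapsto(z(t),[v(t)],\gamma(t))$ be an arc in $\BB^n\times\PP^{n-1}\times V$, with value $((a,0),[e_n],0)$ at $t=0$, along which
\begin{equation}\label{dir}
dg_z(v)\in\CC\,(e_n+\gamma).
\end{equation}

\noindent(1) If $\gamma\equiv0$, then $z''\equiv0$, $[v]\equiv[e_n]$, and $z'(t)$ is extremal for all small $t$.

\noindent(2) If $\gamma\not\equiv0$, then
$$\lim_{t\to0}\frac{|z_n(t)|^2}{|\gamma(t)|^2}\le\frac{1-|a|^2}{1-\lambda^2}.$$
\end{lemma}

\begin{proof}
Replace $g$ by $\phi_a\circ g\circ\phi_a$, and move $(z,[v])$ by $\phi_a$. By the remarks after (\ref{inv}), condition (\ref{dir}) holds with the same $\gamma$, and extremal points correspond to extremal points. The coordinate $z_n$ is multiplied by $j_a(z')$, and $|j_a(a)|^2=(1-|a|^2)^{-1}$. We may thus assume that $a=0$.

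Normalize $v=e_n+\theta$ with $\theta_n=0$. Write $q=e_n+\gamma$ and $dg_z(v)=\mu q$. Then $\mu$ is holomorphic in $t$ and $\mu(0)=\lambda$. By (\ref{metric}) and (\ref{lower}),
\begin{equation}\label{basic}
\begin{split}
\log\Big|\frac\mu\lambda\Big|^2\ \ge\ &\log\frac{1-|g|^2}{1-|z|^2}+\log\Big(|v|^2+\frac{|\<v,z\>|^2}{1-|z|^2}\Big)\\
&-\log\Big(|q|^2+\frac{|\<q,g\>|^2}{1-|g|^2}\Big),
\end{split}
\end{equation}
where $g$ is evaluated at $z(t)$.

Put $\epsilon=|z''|+|\theta|+|\gamma|$. This quantity does not include $|z'|$, which may tend to zero more slowly. By (\ref{normal}) and (\ref{adj}), we have as $t\to0$
\begin{gather*}
|z|^2-|g|^2=|z''|^2-|h(0)z''|^2+O(|z|\,|z''|^2),\\
\<v,z\>=\ov{z_n}+o(\epsilon),\qquad\<q,g\>=\lambda\ov{z_n}+o(\epsilon).
\end{gather*}
Also $|v|^2=1+|\theta|^2$ and $|q|^2=1+|\gamma|^2$. Hence (\ref{basic}) becomes
\begin{equation}\label{expand}
\log\Big|\frac\mu\lambda\Big|^2\ge|z''|^2-|h(0)z''|^2+|\theta|^2+(1-\lambda^2)|z_n|^2-|\gamma|^2+o(\epsilon^2).
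\end{equation}

Suppose first that $\epsilon\not\equiv0$. Write
$$(z'',\theta,\gamma)=t^m(\zeta,\vartheta,\beta)+O(t^{m+1}),\qquad(\zeta,\vartheta,\beta)\ne0.$$
The left side of (\ref{expand}) is harmonic in $t$ and vanishes at $0$. Average (\ref{expand}) over the circle $|t|=r$, divide by $r^{2m}$, and let $r\to0$. This gives
$$
\big(|\zeta|^2-|h(0)\zeta|^2\big)+|\vartheta|^2+(1-\lambda^2)|\zeta_n|^2\le|\beta|^2.
$$
As $\|h(0)\|<1$, it follows that $\beta\ne0$ and $(1-\lambda^2)|\zeta_n|^2\le|\beta|^2$. This proves (2).

The same argument shows that $\gamma\equiv0$ forces $\epsilon\equiv0$. In that case the right side of (\ref{basic}) is zero, so $|\mu|\ge\lambda=\mu(0)$. Thus $\mu\equiv\lambda$, which proves (1).
\end{proof}

\section{Proof of Theorem \ref{main} and its consequences}

By Proposition \ref{imm}, we have $\lambda>0$. If $\lambda=1$, normalize $F(0)=0$. Then $dF_0$ is an isometry, and $F$ is linear by Lemma \ref{schwarz} with $k=n$. We assume that $\lambda<1$, use the notation of \S4, and derive a contradiction.

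\medskip
{\bf Step (I): An analytic set over the extremal points.}
Put $z(\tau)=\tau e_n$. Since $dg_0$ is the identity on $\CC^k\times0$, there is a holomorphic $v(\tau)\in e_n+(\CC^k\times0)$, with $v(0)=e_n$, such that the first $k$ components of $dg_{z(\tau)}(v(\tau))$ vanish. Hence
$$
dg_{z(\tau)}(v(\tau))\in\CC\,(e_n+\gamma(\tau))
$$
for a holomorphic map $\gamma$ from a small disc $U$ into $V$ with $\gamma(0)=0$. By Lemma \ref{arc}(1), $\gamma\not\equiv0$.

Consider the closed analytic set
$$
{\cal W}=\{(z,[v],\tau)\in\BB^n\times\PP^{n-1}\times U:\ dg_z(v)\in\CC\,(e_n+\gamma(\tau))\}.
$$
It is defined by $N-1$ equations in a manifold of dimension $2n$. Each of its irreducible components therefore has dimension at least $2n-N+1\ge2$. Choose a component containing the arc $(z(\tau),[v(\tau)],\tau)$, and let $W$ be its normalization. We regard $z$, $[v]$ and $\tau$ as holomorphic maps on $W$.

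After a substitution $\tau=t^l$, our arc lifts to an arc in $W$ through a point $w_0$ lying over $(0,[e_n],0)$. Along the lifted arc,
\begin{equation}\label{one}
z_n=\tau\not\equiv0.
\end{equation}
Let $E$ be the connected component of $\{\tau=0\}\subset W$ that contains $w_0$. It has pure dimension $\dim W-1\ge1$.

Let $E^*$ be the set of points of $E$ at which $z''=0$, $[v]=[e_n]$ and $z'$ is extremal. It is a closed analytic subset of $E$ containing $w_0$. By Lemma \ref{arc}(1), it contains every arc in $E$ through any of its points. By the curve selection lemma it is then open in $E$, so $E^*=E$. Since the normalization map is finite, it follows that
\begin{equation}\label{finite}
z':E\to\BB^k\quad\hbox{is proper and has finite fibers.}
\end{equation}

\medskip
{\bf Step (II): The maximum principle.}
Take an arc in $W$ which passes through a point of $E$ and is not contained in $E$. Let $a$ be the value of $z'$ at that point. Since $\gamma(\tau)=O(\tau)$, Lemma \ref{arc}(2) gives
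\begin{equation}\label{bound}
\lim\Big|\frac{z_n}\tau\Big|\le C\sqrt{1-|a|^2},\qquad C=\frac{|\gamma'(0)|}{\sqrt{1-\lambda^2}}.
\end{equation}

Apply this to transversal arcs at generic points of each irreducible component of $E$. We see that the meromorphic function $u=z_n/\tau$ has no pole along these components. As $W$ is normal, $u$ is holomorphic near $E$. Every point of $E$ lies on an arc not contained in $E$. Thus (\ref{bound}) and (\ref{one}) give
$$
|u|\le C\sqrt{1-|z'|^2}\ \hbox{ on }E,\qquad u(w_0)=1.
$$

Let $E_0$ be an irreducible component of $E$ through $w_0$. By (\ref{finite}), the set $\{|u|\ge1\}\cap E_0$ is compact, and it is not empty. So $|u|$ attains its maximum on $E_0$, and $u\equiv1$ on $E_0$. Then $E_0$ is compact, and $z'$ is constant on it. This contradicts (\ref{finite}), because $\dim E_0\ge1$. Theorem \ref{main} is proved. \hfill$\Box$

\medskip
\begin{proof}[Proof of Theorem \ref{siu}]
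We use the form of Alexander's theorem for correspondences. It states that, for $n\ge2$, an irreducible $n$-dimensional analytic subset of $\BB^n\times\BB^n$ with both projections proper is the graph of an automorphism. Indeed, by Bedford and Bell \cite{BB} such a correspondence extends across the boundary. At a generic boundary point it is then given by a local biholomorphism between pieces of the sphere, and this is an automorphism by the Poincar\'e--Alexander theorem \cite[Chapter 15]{Ru}.

For $\gamma\in\Gamma$, both projections of the analytic set $\{(z,w):F(w)=\gamma(F(z))\}$ are proper, finite and surjective. This set therefore has an irreducible component of dimension $n$. So there is $\sigma_\gamma\in{\rm Aut}(\BB^n)$ with $F\circ\sigma_\gamma=\gamma\circ F$.

Choose a compact set $K\subset M$ with $\Gamma K=M$, and let $K_1$ be its closed $1$-neighborhood in $(\BB^N,d)$. Let $R_0$ be the diameter of the compact set $F^{-1}(K_1)$. Suppose that $d(F(z),F(w))\le1$, and choose $\gamma$ with $\gamma(F(z))\in K$. Then $\sigma_\gamma(z)$ and $\sigma_\gamma(w)$ lie in $F^{-1}(K_1)$, so $d(z,w)\le R_0$. Hence $m_F(R)\ge1$ for $R>R_0$, and Theorem \ref{main} applies.
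\end{proof}

\begin{proof}[Proof of Corollary \ref{rep}]
A discrete subgroup of ${\rm Aut}(\BB^N)$ fixing a boundary point is virtually nilpotent, so $\rho(\Gamma)$ fixes no boundary point. By Corlette's existence theorem \cite{Co}, there is then a $\rho$-equivariant harmonic map $F:\BB^n\to\BB^N$.

Let $\Gamma_0\subset\Gamma$ be torsion free of finite index. The induced map $\BB^n/\Gamma_0\to\BB^N/\rho(\Gamma_0)$ is a homotopy equivalence, so it has real rank $2n\ge4$ at some point. Siu's theorem \cite{Si} says that a harmonic map from a compact K\"ahler manifold into a ball quotient, of real rank at least four at some point, is holomorphic or antiholomorphic. After precomposing with complex conjugation if necessary, and conjugating $\Gamma$ accordingly, we may assume that $F$ is holomorphic.

Let $K$ be compact with $\Gamma K=\BB^n$. Only finitely many $\gamma\in\Gamma$ are such that $\rho(\gamma)F(K)$ comes within distance $1$ of $F(K)$. Hence $d(F(z),F(w))\le1$ implies a uniform bound on $d(z,w)$, and Theorem \ref{main} applies.
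\end{proof}

\section{Proof of Theorem \ref{holder}}

We follow the scheme of L\o w and Forstneri\v c, adding sums of peak functions that are almost orthogonal to the given map. To get a H\"older limit, each step must remove a fixed fraction of the largest value of $1-|f|^2$ on the sphere, while the frequency grows only by a fixed factor. The lower bound needed for this is a uniform transversality statement of the kind introduced by Donaldson \cite{Don}; see \cite{IMP} for contact manifolds. We derive it from the Lov\'asz local lemma.

In this section $S=\p\BB^n$, and $C$ denotes constants depending only on $n$. The function $\varrho(x,y)=|1-\<x,y\>|^{1/2}$ is a metric on $S$, with $|x-y|/\sqrt2\le\varrho\le|x-y|^{1/2}$. Its balls of radius $r\le\sqrt2$ have area comparable to $r^{2n}$ \cite[\S5.1]{Ru}.

For $\nu\ge4$, put $\varrho_\nu=\sqrt\nu\,\varrho$, and let $\Lambda\subset S$ be a maximal $1$-separated set for $\varrho_\nu$. The cells $Q_p=\{x\in S:\varrho_\nu(x,p)\le1\}$, $p\in\Lambda$, cover $S$. Moreover,
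\begin{equation}\label{count}
\#\{p\in\Lambda:\varrho_\nu(x,p)\le T\}\le C(1+T)^{2n}\qquad(x\in S,\ T\ge0).
\end{equation}
The functions
$$\psi_p(z)=\exp\Big(-\sqrt{1+\nu(1-\<z,p\>)}\Big)$$
are holomorphic near $\ov{\BB^n}$. They satisfy
\begin{equation}\label{peak}
|\psi_p(z)|\le e^{-\sqrt{\nu|1-\<z,p\>|/2}}\ \hbox{ on }\ov{\BB^n},\qquad|\psi_p|\ge e^{-\sqrt2}\ \hbox{ on }Q_p.
\end{equation}

For $x,y\in S$ with $\varrho_\nu(x,y)\le2$, put
$$[x,y]=\nu|\<x-y,x\>|+\sqrt\nu\,|x-y|\le4\varrho_\nu(x,y).$$
Then $\nu|\<x-y,p\>|\le(1+\sqrt2\,\varrho_\nu(x,p))[x,y]$. Differentiating $e^{-\sqrt\omega}$, we get
\begin{equation}\label{lip}
|\psi_p(x)-\psi_p(y)|\le Ce^{-\varrho_\nu(x,p)/2}\,[x,y].
\end{equation}
By (\ref{count})--(\ref{lip}), every sum $P=\sum a_p\psi_p$ with vector coefficients $|a_p|\le1$ satisfies $|P|\le C_0$ on $S$ and $|P(x)-P(y)|\le C[x,y]$. Here $C_0$ depends only on $n$.

\begin{lemma}\label{LLL}
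There is $\eta=\eta(n)>0$ with the following property. Let $\Lambda'\subset\Lambda$, and let $V_p\subset\CC^N$ be an $n$-dimensional subspace for each $p\in\Lambda'$. Then there are $a_p\in V_p$ with $|a_p|\le1$ such that $P=\sum_{p\in\Lambda'}a_p\psi_p$ satisfies $|P|\ge\eta$ on $\bigcup_{p\in\Lambda'}Q_p$.
\end{lemma}

\begin{proof}
Choose the $a_p$ independently and uniformly in the unit balls of the $V_p$. Let $\eta$ be small. For $p\in\Lambda'$, let $P_p$ be the part of $P$ formed by the points of $\Lambda'$ within $\varrho_\nu$-distance $T$ of $p$. By (\ref{count}) and (\ref{peak}), we can take $T=C\log(1/\eta)$ so that $|P-P_p|\le\eta$ on $Q_p$. Let $A_p$ be the event that $\min_{Q_p}|P_p|\le2\eta$.

Take coordinates in which $p=e_n$. The points of $Q_p$ have the form
$$x=\big(u/\sqrt\nu,\ e^{is/\nu}\sqrt{1-|u|^2/\nu}\,\big),$$
where $(u,s)$ lies in a fixed bounded subset of $\CC^{n-1}\times\RR$. On $Q_p$, the quantity $[x,y]$ is at most $C$ times the Euclidean distance between the parameters. So there is a set of at most $C\eta^{-(2n-1)}$ points of $Q_p$, independent of the coefficients, such that $A_p$ implies $|P_p|\le C\eta$ at one of them.

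Fix such a point $x$, and fix all coefficients except $a_p$. Since $|\psi_p(x)|\ge e^{-\sqrt2}$ and $\dim_\CC V_p=n$, the probability that $|P_p(x)|\le C\eta$ is at most $C\eta^{2n}$. Thus $A_p$ has probability at most $C\eta$.

The event $A_p$ is independent of the family of all $A_{p'}$ with $\varrho_\nu(p,p')>2T$, and there are at most $D=C(1+T)^{2n}$ other events. The local lemma \cite[Chapter 5]{AS} states that, with positive probability, none of the events occurs, provided that each has probability at most $1/(e(D+1))$. This holds when $\eta$ is small enough in terms of $n$.
\end{proof}

Let $f$ be holomorphic near $\ov{\BB^n}$ with values in $\CC^N$, and write $\delta_f=1-|f|^2$. We call $f$ {\it $(\Delta,\nu,\epsilon)$-regular} if, for all $x,y\in S$,
\begin{gather*}
\delta_f(x)\le\Delta,\qquad|f(x)-f(y)|\le\epsilon\sqrt\Delta\,\varrho_\nu(x,y),\\
|\delta_f(x)-\delta_f(y)|\le\epsilon\Delta\,\varrho_\nu(x,y).
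\end{gather*}

\begin{lemma}\label{step}
There are constants $\theta,\epsilon_0\in(0,1)$ and $K,C_1>1$, depending only on $n$, with $C_1\epsilon_0\le(1-\theta)/4$, such that the following holds. If $N>n$ and $f$ is $(\Delta,\nu,\epsilon)$-regular with $\epsilon\le\epsilon_0$, then there is a map $G$, holomorphic near $\ov{\BB^n}$, with these properties:

\noindent(1) $f+G$ is $(\theta\Delta,K\nu,\epsilon_0)$-regular.

\noindent(2) $\delta_{f+G}\ge\min(\delta_f,3\Delta/8)-C_1\epsilon\Delta$ on $S$.

\noindent(3) On $S$, $|G|\le\sqrt\Delta$ and $|G(x)-G(y)|\le C\sqrt\Delta\,\varrho_\nu(x,y)$.

\noindent(4) $|G(z)|\le C\sqrt\Delta\,\nu^ne^{-\sqrt{\nu(1-|z|)/2}}$ on $\BB^n$.
\end{lemma}

\begin{proof}
Let $\Lambda'=\{p\in\Lambda:\delta_f(p)\ge7\Delta/10\}$. Since $N-1\ge n$, we can choose $n$-dimensional subspaces $V_p$ orthogonal to $f(p)$. Take $P$ from Lemma \ref{LLL}, and put $G=\kappa\sqrt\Delta\,P$ with $\kappa=1/(\sqrt8\,C_0)$. Then $|G|^2\le\Delta/8$ on $S$, and (3) and (4) follow from (\ref{count})--(\ref{lip}).

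By the choice of $V_p$,
$$
\<G(x),f(x)\>=\kappa\sqrt\Delta\sum_{p\in\Lambda'}\psi_p(x)\,\<a_p,f(x)-f(p)\>.
$$
By (\ref{count})--(\ref{lip}) and the regularity of $f$, this function is bounded by $C\epsilon\Delta$ on $S$. Its Lipschitz constant for $\varrho_\nu$ is also at most $C\epsilon\Delta$. We now estimate
\begin{equation}\label{defect}
\delta_{f+G}=\delta_f-|G|^2-2\,{\rm Re}\<G,f\>.
\end{equation}

If $\delta_f(x)\ge\Delta/2$, then $\delta_{f+G}(x)\ge3\Delta/8-C\epsilon\Delta$. If $\delta_f(x)<\Delta/2$, then $\varrho_\nu(x,p)\ge1/(5\epsilon)$ for all $p\in\Lambda'$, so $|G(x)|^2\le C\epsilon\Delta$. This proves (2).

Assume that $\epsilon_0\le1/10$. If $\delta_f(x)\ge4\Delta/5$, then $x\in Q_p$ for some $p\in\Lambda'$, so $|G(x)|^2\ge\kappa^2\eta^2\Delta$. Put $c_0=\min(1/5,\kappa^2\eta^2)$. At every point of $S$ we obtain $\delta_{f+G}\le(1-c_0+C\epsilon)\Delta$. Set $\theta=1-c_0/2$, and choose $\epsilon_0$ so small that $\delta_{f+G}\le\theta\Delta$ and $C_1\epsilon_0\le(1-\theta)/4$.

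Finally, by (3) and (\ref{defect}), the Lipschitz constants of $f+G$ and $\delta_{f+G}$ for $\varrho_\nu$ are at most $C\sqrt\Delta$ and $C\Delta$. Since $\varrho_{K\nu}=\sqrt K\varrho_\nu$, property (1) holds once $K\ge(C/\epsilon_0\theta)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
Replacing $z$ by $rz$ with $r<1$, we may start from a map $f_0$ which is holomorphic near $\ov{\BB^n}$ and satisfies $\delta_{f_0}>0$ on $S$. Choose $J$ with $\theta^J\le\min_S\delta_{f_0}$. We construct maps $f_{j+1}=f_j+G_j$ by applying Lemma \ref{step} with $\Delta=\theta^j$ and a frequency $\nu_j$.

A map holomorphic near $\ov{\BB^n}$ with $\delta_f\le\Delta$ on $S$ is $(\Delta,\nu,\epsilon)$-regular for any given $\epsilon$, once $\nu$ is large. So in the first $J$ steps we may take $\epsilon$ as small as we please. By Lemma \ref{step}(1) and (2), we can then arrange that
\begin{equation}\label{pinch}
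\theta^j/4\le\delta_{f_j}\le\theta^j\quad\hbox{on }S
\end{equation}
for $j=J$.

Choose $\nu_J$ so large that $f_J$ is $(\theta^J,\nu_J,\epsilon_0)$-regular. From now on use $\epsilon=\epsilon_0$ and $\nu_{j+1}=K\nu_j$, as Lemma \ref{step}(1) allows. Since $C_1\epsilon_0\le(1-\theta)/4$, inequality (\ref{pinch}) persists for all $j\ge J$.

Fix $\alpha\in(0,1/2)$ with $K^\alpha\sqrt\theta<1$. It depends only on $n$. By Lemma \ref{step}(3), for $x,y\in S$ we have
$$
|G_j(x)-G_j(y)|\le C\theta^{j/2}\min\big(1,\sqrt{\nu_j|x-y|}\big)\le C\theta^{j/2}\nu_j^\alpha\,|x-y|^\alpha.
$$
Thus $F=f_0+\sum G_j$ converges uniformly on $\ov{\BB^n}$, and its boundary values belong to $C^\alpha(S)$. Being their Poisson integral, $F$ belongs to $C^\alpha(\ov{\BB^n})$. By (\ref{pinch}), $|F|=1$ on $S$.

By Lemma \ref{step}(4), $F$ is as close as we wish to $f_0$ on a given compact set if $\nu_0,\dots,\nu_J$ are large. In particular we can ensure that $|F(0)|<1$. Then $F$ is a proper map from $\BB^n$ into $\BB^N$.

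For the last assertion, choose $f_0$ so that its components and the constant $1$ are linearly independent. This property is open under locally uniform convergence.
\end{proof}

\bigskip
{\bf Remark A}: Theorem \ref{main} contains the theorem of Cao and Mok. By compactness, the lift of a holomorphic immersion of a compact ball quotient has $m_F(R)>0$ for all small $R$. The proof given here uses neither Chern classes nor integration over a quotient.

\bigskip
{\bf Remark B}: Theorem \ref{main} has a local form. Let $2\le n\le N\le2n-1$ and $R,\epsilon>0$. There is $T=T(n,R,\epsilon)$ with the following property. If a holomorphic map $F:\BB^n\to\BB^N$ shortens some tangent vector at $z_0$ by a factor at most $1-\epsilon$, then within distance $T$ of $z_0$ there are points $z,w$ with $d(z,w)=R$ and $d(F(z),F(w))<\epsilon$. Otherwise, normalizing $z_0=0$ and $F(0)=0$, Montel's theorem would produce a nonlinear limit $g$ with $m_g(R)\ge\epsilon$.

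\bigskip
{\bf Remark C}: The proof of Theorem \ref{siu} uses the group only to show that $m_F(R)>0$ for large $R$. By Example \ref{ex}, this property alone cannot give the Siu--Mok conjecture for $N\ge2n$. A proof in that range will have to make further use of the group.

\end{document}
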